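\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{scheme}{{\bf Scheme}}
\newtheorem{remark}{\textbf{Remark}}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\ve}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sE}{\mathsf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\tw}{\tilde w}
\newcommand{\tth}{\tilde\theta}

\begin{document}

\title{Prescribed Global Attractors for the Three-Dimensional Navier-Stokes Equations Using a Quadratization Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the incompressible Navier-Stokes equations with a smooth, time independent force on a thin periodic box, and ask which dynamical systems can be the whole global attractor. The main obstacle is that all weak solutions have to be controlled, for a force that is far from small. We overcome it by representing a prescribed nonlinear stress as the square of an auxiliary velocity field, a step that resembles invariant energy quadratization. Every dissipative vector field on $\R^n$ is realized up to an arbitrarily small $C^1$ error: each Leray-Hopf solution becomes smooth, and the global attractor is bi-Lipschitz conjugate to the attractor of the perturbed field. In particular, there are forces for which no steady or periodic flow is stable and the only minimal attractor is chaotic, of arbitrarily large dimension.
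\end{abstract}

\begin{keywords}
Navier-Stokes equations, global attractor, Leray-Hopf solution, thin domain, strange attractor, energy quadratization
\end{keywords}

\begin{AMS}
35Q30, 35B41, 37L30, 76D05
\end{AMS}

\section{Introduction}
This paper is concerned with the long time behavior of a viscous incompressible fluid under a steady force. Since the work of Ruelle and Takens \cite{RT}, turbulence has been pictured as chaotic motion on a finite dimensional attractor; see also \cite{Yu}. Two conjectures of Kolmogorov, recorded in \cite[Ch.~I]{AK}, concern the minimal attractors as the Reynolds number grows. The weak one says that the largest of their dimensions becomes large. The strong one says that even the smallest does, so that no stable laminar flow survives anywhere in the phase space. Behind it lies a basic existence question. Is there any steady force for which \emph{all} stable regimes are chaotic and of high dimension? More generally, which dynamical systems can be the global attractor?

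These questions are not local. A bifurcation analysis or a horseshoe construction describes one region of the phase space, and leaves room for a stable steady flow in another. In three dimensions the other regions may also contain singular solutions. The energy method controls all solutions at once, but in its usual form it needs a small force, and then the attractor is a point.

Much is known about complicated invariant subsets. Following the realization method of Pol\'a\v cik \cite{Po}, Vakulenko \cite{V1,V2} realized arbitrary vector fields in convection models with designed heat sources. He points out in \cite{V1} that his invariant manifolds need not attract globally, and that it is unclear how to treat the plain viscous fluid. Tao \cite{Tao} and Torres de Lizaur \cite{TdL} embedded finite dimensional dynamics in the Euler equations on manifolds of high dimension. The recent preprint \cite{Ch} establishes chaos for the Navier-Stokes equations themselves, and also obtains a global attractor for the Leray solutions on thin tori. Global attractors in thin domains go back to Raugel and Sell \cite{RS}; see also \cite{IR}. To our knowledge, none of these works determines a chaotic global attractor completely, or excludes stable laminar flows beside the chaotic ones.

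Our aim is to answer both questions on thin periodic boxes. We show that the global attractor can be prescribed, up to a small $C^1$ perturbation of the generating vector field. One step resembles the \emph{invariant energy quadratization} (IEQ) used by Yang and Yu \cite{YY}, which extends the method of \cite{GT}. There a nonlinear potential, shifted by a constant, is written as the square of a new variable. The new variable obeys a linear equation, and the quadratic energy law holds whether or not it agrees with its definition. Our construction runs in the opposite direction. We first design a system with a convenient nonlinear stress, and then recognize the Navier-Stokes equations as its quadratization. Producing a stress by small scale oscillations is familiar from \cite{FSS,DS}, and the last stage of our design is a recurrent network as in \cite{FN}.

Section 2 introduces the model and its energy law, and states the results. Section 3 presents the quadratization, proves that all weak solutions become regular, and reduces the attractor to an integral equation. In Section 4 we design the kernel of that equation. Section 5 completes the proofs, and Section 6 describes what remains open.

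\section{The thin box model and its energy law}
Let $\T=\R/2\pi\mathbb Z$ and $\Omega_\ve=\T^2\times(\R/2\pi\ve\mathbb Z)$ with $0<\ve\le1$. We consider
\begin{equation}\label{NS}
u_t+(u\cdot\nabla)u-\Delta u+\nabla p=f,\qquad \dv u=0,\qquad \int_{\Omega_\ve}u=0 .
\end{equation}
Any other viscosity is reduced to $1$ by scaling $u$, $t$ and $f$. A Leray-Hopf solution is a weakly continuous weak solution in $L^\infty_{loc}L^2\cap L^2_{loc}H^1$ that satisfies the energy inequality from the initial time and from almost every later time. A solution is \emph{complete} if it is defined for all $t\in\R$ and bounded in $L^2$. We let $\cA$ be the set of values of complete solutions.

Write points as $(x,\ve\zeta)$ with $x\in\T^2$ and $\zeta\in\T$. Let $\av\cdot$ be the average in $\zeta$, $\|a\|^2=\int_{\T^2}\av{|a|^2}$, $\nabla_\ve=(\ve\nabla_x,\partial_\zeta)$ and $a\odot b=a\otimes b+b\otimes a$. The subscript $h$ denotes horizontal components, and $\PP$ is the Leray projection. The force will be
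\begin{equation}\label{force}
f=-\ve^{-1}\Delta\Theta(x)\,e_3+\ve^{-2}F(x,\zeta).
\end{equation}
Here $\Theta$ is smooth with mean zero, and $F$ is a finite sum of smooth horizontal fields times $\cos l\zeta$, $l\ge1$. Split the velocity as
\[
u=\big(v(t,x),\,\ve^{-1}\theta(t,x)\big)+w(t,x,\zeta),\qquad \av w=0 .
\]
Then $\dv v=\dv_\ve w=0$, and \eqref{NS} becomes
\begin{eqnarray}
&&v_t-\Delta v+\PP\dv\big(v\otimes v+\av{w_h\otimes w_h}\big)=0,\label{eqv}\\
&&\theta_t-\Delta\theta+\dv\big(\theta v+\ve\av{w_3w_h}\big)=-\Delta\Theta,\label{eqth}\\
&&\ve^2w_t-\Delta_\ve w+\PP_\ve\dv_\ve(\Pi-\av\Pi)=\PP_\ve F,\label{eqw}
\end{eqnarray}
where $\Pi=\theta e_3\odot w+\ve v\odot w+\ve w\otimes w$.

Given a solution, let $\theta_0$ solve
\[
\partial_t\theta_0+v\cdot\nabla\theta_0-\Delta\theta_0=-\Delta\Theta,\qquad \theta_0(0)=0,
\]
and put $\tth=\theta-\theta_0$ and $\Gamma(t)=1+\|\nabla\theta_0\|$. In this section and in Section 3.1, the constants $C$ may depend on $\Theta$ and $F$, but not on $\ve$ or the solution.

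\begin{lemma}\label{lem:energy}
Every Leray-Hopf solution satisfies
\begin{equation}\label{laws}
\begin{aligned}
\tfrac12\tfrac d{dt}\|\theta\|^2+\|\nabla\theta\|^2&=\ve(\av{w_3w_h},\nabla\theta)-(\Delta\Theta,\theta),\\
\tfrac12\tfrac d{dt}\|\tth\|^2+\|\nabla\tth\|^2&=\ve(\av{w_3w_h},\nabla\tth).
\end{aligned}
\end{equation}
Moreover $\int_t^{t+1}\Gamma^2\le C$, and $\|\theta_0\|_\infty$ is at most an absolute multiple of $\|\Delta\Theta\|_\infty$. After a time depending only on $\|u(0)\|$,
\begin{equation}\label{crude}
\|\tth\|+\ve\|v\|+\ve\|w\|\le C .
\end{equation}
\end{lemma}
\begin{proof}
Ladyzhenskaya's inequality on $\T^2$, applied to $v$, $\theta$, $\theta_0$ and $\av{|w|^2}^{1/2}$, shows that all the fluxes are in $L^2_{loc}L^2$. Hence we may take the inner products of the equations for $\theta$, $\tth$ and $\theta_0$ with these functions. This gives \eqref{laws} and the bound on $\Gamma$.

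The propagator of $\partial_t+v\cdot\nabla-\Delta$ is a contraction in $L^\infty$. On mean zero functions it decays like $e^{-t}$ in $L^2$. By Nash's argument \cite{Na}, it maps $L^2$ to $L^\infty$ in unit time with a bound independent of the divergence free drift. Duhamel's formula now bounds $\theta_0$. Finally $(f,u)\le C\ve^{-1}\|\nabla u\|$, so the energy inequality gives \eqref{crude}.
\end{proof}

We fix a small absolute constant $\kappa\in(0,1)$. It is only used to absorb terms whose other coefficients are absolute. We always take $\|\Delta\Theta\|_\infty$ so small that
\begin{equation}\label{small}
\|\Theta\|_\infty\le\kappa/4,\qquad \|\theta_0\|_\infty\le\kappa/4 .
\end{equation}
No smallness is imposed on $F$.

We use three classical facts; see \cite{RRS} for background. First, data in $H^1$ generate a strong solution with $t^{1/4}\|u(t)\|_\infty\to0$ as $t\to0$. It is unique among Leray-Hopf solutions, and it remains smooth as long as it is bounded. Second, on $\T^2$,
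\begin{equation}\label{heat}
\|e^{t\Delta}\PP\dv\|_{L^p\to L^q}\le Ct^{-\frac12-\frac1p+\frac1q}e^{-3t/4},\qquad 1<p\le q\le\infty,
\end{equation}
and the same holds without $\PP$. Third, the kernel $O(s,x,\zeta)$ of $\Pi\mapsto e^{s\Delta}\PP\dv(\Pi-\av\Pi)$ on $\R^2\times\T$ satisfies
\begin{equation}\label{oseen}
\int_{\R^2\times\T}(1+|x|)^{1/4}|O(s,x,\zeta)|\le Cs^{-1/2}e^{-s/2}.
\end{equation}
For $s\le1$ this follows by periodizing the bound $C(\sqrt s+|\cdot|)^{-4}$ for the kernel on $\R^3$. For $s\ge1$ it follows from the Fourier series in $\zeta$, whose zero mode is absent.

We can now state the results. On $\R^n$ we use the maximum norm. For a vector field $\tilde g$ on $Q=[-2,2]^n$, let $A(\tilde g)$ be the union of the orbits that stay in $Q$ for all $t\in\R$.

\begin{theorem}\label{main}
Let $g\in C^1(\R^n;\R^n)$ satisfy $g(X)=-X$ for $|X|\ge1$, and let $\delta>0$. There are $\Theta$, $F$, $\mu>0$ and $\ve_0>0$ such that the following holds for \eqref{NS}-\eqref{force} whenever $\ve<\ve_0$.

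{\rm(i)} Every Leray-Hopf solution is smooth after a finite time, and its distance to $\cA$ in $H^2$ tends to zero. Both statements are uniform for data bounded in $L^2$.

{\rm(ii)} There are a vector field $\tilde g$ with $\|\tilde g-g\|_{C^1(Q)}<\delta$ and a bi-Lipschitz bijection $\Phi:A(\tilde g)\to\cA\subset H^2$. The complete solutions are exactly the curves $\Phi(X(t))$, where $X'=\mu\tilde g(X)$ and $X(t)\in Q$ for all $t$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\Sigma$ be a transitive hyperbolic attractor of a smooth flow on $\R^n$. There are $\ve$ and a smooth steady force for which \eqref{NS} has an asymptotically stable invariant set $\Sigma'$, orbit equivalent to $\Sigma$, that is contained in every nonempty compact Lyapunov stable invariant set.
\end{corollary}

For example, $\Sigma$ may be a suspended solenoid, or the suspension of a hyperbolic automorphism of $\T^d$ with contracting normal directions. In the second case the only minimal attractor is chaotic and has topological dimension $d+1$. No steady or periodic flow is then stable.

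\section{Quadratization and reduction}
There are four difficulties: (i) the equations offer only one quadratic nonlinearity; (ii) weak solutions may be singular; (iii) the attractor must be described by finitely many signals; and (iv) these signals must obey a prescribed differential equation. We treat (i)-(iii) here and (iv) in Section 4.

For (i) we introduce a new variable. Setting $\ve=0$ in \eqref{eqw} gives the linear equation
\begin{equation}\label{W}
-W_{\zeta\zeta}+\vartheta W_\zeta=F(x,\zeta),\qquad\av W=0,
\end{equation}
with $\vartheta=\theta$. Its solution $W(x,\zeta,\vartheta)$ is horizontal, and all its derivatives are bounded on $\T^2\times\T\times\R$. Put $\sE=e_1\otimes e_1$, and let $I$ be the $2\times2$ identity.

\begin{lemma}\label{lem:quad}
Let $\chi_1,\dots,\chi_N\in C^\infty(\T^2)$ have disjoint supports, and let $\varsigma_i\in C^1[-1,1]$ be even. There is $F$ such that
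\begin{equation}\label{quad}
\av{W\otimes W}=-\sum_i\chi_i(x)^2\,\hat\varsigma_i(\vartheta)\,\sE+\pi_0(x,\vartheta)I,
\end{equation}
where $\pi_0$ is scalar and the smooth functions $\hat\varsigma_i$ are as close as we wish to $\varsigma_i$ in $C^1[-1,1]$.
\end{lemma}
\begin{proof}
For $F=\sum_{i,l}\chi_if_{il}\cos l\zeta$ we have
\[
\av{W\otimes W}=\sum_{i,l}\frac{\chi_i^2\,f_{il}\otimes f_{il}}{2l^2(l^2+\vartheta^2)} .
\]
Take each $f_{il}$ parallel to $e_1$ or to $e_2$. Since $e_2\otimes e_2=I-\sE$, we can make $\hat\varsigma_i$ any real linear combination of the functions $(l^2+\vartheta^2)^{-1}$. Expand $l^2/(l^2+\vartheta^2)=\sum_j(-\vartheta^2/l^2)^j$ and let $l\to\infty$. By induction on $j$, the $C^1$ closure of these combinations contains every $\vartheta^{2j}$, and hence every even function.
\end{proof}

\begin{remark}\rm
Identity \eqref{quad} plays the role of $W^2=G(\phi)+C$ in \cite{YY}. The additive constant is replaced by $\pi_0I$, which goes into the pressure. As in IEQ, the energy inequality does not require $w=W$. We use it next to show that $w$ approaches $W$ from arbitrary data.
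\end{remark}

\subsection{Energy stability for all weak solutions}

\begin{theorem}\label{thm:absorb}
Assume \eqref{small}. There are $C_*$ and $\ve_1>0$, depending only on $\Theta$ and $F$, with the following property. For $\ve<\ve_1$, after a time depending only on $\ve$ and $\|u(0)\|$, every Leray-Hopf solution is smooth and satisfies
\begin{equation}\label{absorb}
\|\theta\|_\infty\le\kappa,\qquad\|v\|_\infty+\|w\|_\infty\le C_* .
\end{equation}
\end{theorem}
\begin{proof}
We work at times for which \eqref{crude} holds.

{\bf Step 1: a comparison field.} Let $L\ge1$ be a constant to be fixed. Below, $C$ is independent of $L$, the constant $C_L$ may depend on it, and $\ve$ is small depending on $L$. Define
\[
\theta^\flat=e^{L^2\ve^2\Delta}\theta_0+e^{L^{-2}\Delta}\tth,\qquad
Z=\big(W^\flat,\,-\ve\dv_x\partial_\zeta^{-1}W^\flat\big),
\]
where $W^\flat=W(x,\zeta,\theta^\flat(t,x))$. Then $\dv_\ve Z=0$ and $\av Z=0$. Put $\tw=w-Z$ and
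\[
E=\ve^2\|v\|^2+\|\tth\|^2+\ve^2\|\tw\|^2,\qquad
D=\ve^2\|\nabla v\|^2+\|\nabla\tth\|^2+\|\nabla_\ve\tw\|^2 .
\]
Poincar\'e's inequality gives $E\le D$ and $\|\tw\|^2\le D$. We write $\varrho$ for any quantity bounded by $CL^{-1}\sqrt D+C_L\ve\Gamma$.

Heat kernel bounds, \eqref{small} and \eqref{crude} give $\|\theta^\flat\|_\infty\le C_L$ and
\[
\ve\|\nabla\theta^\flat\|_\infty+\ve^2\|\nabla^2\theta^\flat\|_\infty\le C/L,\qquad
\|\nabla\theta^\flat\|+\ve\|\nabla^2\theta^\flat\|\le C_L\Gamma .
\]
They also give $\|\theta-\theta^\flat\|\le L\ve\|\nabla\theta_0\|+L^{-1}\|\nabla\tth\|=\varrho$. Consequently
\begin{equation}\label{Z1}
\begin{gathered}
\|Z\|_\infty+\|\nabla_\ve Z\|_\infty\le C,\qquad\ve\|\nabla_xZ\|_\infty\le C/L,\\
\ve\|\nabla_xZ\|+\|\partial_\zeta Z_3\|+\|\partial_\zeta^2Z_3\|\le C_L\ve\Gamma .
\end{gathered}
\end{equation}

We also need the time derivative. The flux $\nabla\theta_0-\theta_0v$ has $L^2$ norm at most $\Gamma+\|v\|$. The flux $\tth v+\ve\av{w_3w_h}$ has $L^1$ norm at most $C/\ve$, by \eqref{crude}. The equations for $\theta_0$ and $\tth$ therefore give
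\[
\ve^2\|\theta^\flat_t\|+\ve^3\|\nabla\theta^\flat_t\|\le CL^{-1}\ve(\Gamma+\|v\|)+C_L\ve=\varrho .
\]
Together with \eqref{Z1}, this yields
\begin{equation}\label{Z2}
\ve^2\|Z_t+v\cdot\nabla_xZ\|=\varrho .
\end{equation}

{\bf Step 2: the relative energy.} Testing \eqref{NS} with $Z$ and using the energy inequality, we get
\[
\tfrac12\tfrac d{dt}\|u-Z\|^2+\|\nabla(u-Z)\|^2\le(f-Z_t+\Delta Z-u\cdot\nabla Z,\,u-Z),
\]
in the integrated sense from almost every time. Multiply by $\ve^2$, subtract the first law in \eqref{laws} and add the second. The result is
\begin{equation}\label{rel}
\begin{aligned}
\tfrac12E'+D\le{}&(F+\Delta_\ve Z-\theta Z_\zeta,\tw)-\ve^2(Z_t+v\cdot\nabla_xZ,\tw)-\ve(w\cdot\nabla_\ve Z,\tw)\\
&+\ve^2(\av{Z_h\otimes w_h},\nabla v)+\ve(\av{Z_3w_h},\nabla\tth)-\ve(\av{\tw_3w_h},\nabla\theta_0).
\end{aligned}
\end{equation}
By \eqref{W}, the field $F+Z_{\zeta\zeta}-\theta^\flat Z_\zeta$ has only a vertical component, and by \eqref{Z1} its norm is $\varrho$. The remaining parts of the first term are $-\ve^2(\nabla_xZ,\nabla_x\tw)$ and $-((\theta-\theta^\flat)Z_\zeta,\tw)$. Hence the first term is at most $\varrho\sqrt D$. So is the second, by \eqref{Z2}.

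The next three terms are at most $C\ve(1+\sqrt D)\sqrt D$, because $\|w\|\le C+\sqrt D$. In the last term we write $w_h=Z_h+\tw_h$ and integrate the second part by parts. This bounds it by $C\ve\Gamma\sqrt D+3\|\theta_0\|_\infty D$.

We now fix $L$ large and use \eqref{small}. For small $\ve$ we obtain $E'+D\le C\ve^2\Gamma^2$. Since $E\le D$, Gronwall's inequality shows that after a further time $2\log(1/\ve)$,
\begin{equation}\label{J}
E\le C\ve^2,\qquad\int_t^{t+1}J\le C,\qquad\text{where } J=\Gamma^2+D/\ve^2 .
\end{equation}

{\bf Step 3: regularity.} By Fubini's theorem, the next unit interval contains a time $t_0$ from which the energy inequality holds and for which
\[
J(t_0)+\int_{t_0}^{t_0+1}(t-t_0)^{-1/2}J\,dt\le C .
\]
Shift $t_0$ to $0$. Then $u(0)\in H^1$, so $u$ is strong for a while. Let $\omega(t)=1+(\ve^2/t)^{1/4}$. The bound
\begin{equation}\label{boot}
\|\theta\|_\infty+\ve\|v\|_\infty+\ve\|w\|_\infty\le\kappa\,\omega(t)
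\end{equation}
holds for small $t>0$. Suppose that it holds on $(0,T)$. We improve it with constants independent of $T$.

After dilating $\Omega_\ve$ by $1/\ve$, the $H^1$ norm of $\tw(0)$ is at most $C\ve^{-1}\sqrt{D(0)}\le C$. Its $L^6$ norm is therefore bounded, and $\|e^{t\Delta}w(0)\|_\infty\le C\omega(t)$. The contribution of $F$ to Duhamel's formula for \eqref{eqw} is bounded, since the Fourier coefficients of $F$ are summable. Let $M=\sup_{(0,T)}\|w\|_\infty/\omega$. By \eqref{oseen} and \eqref{boot}, the contribution of $\Pi$ is at most an absolute multiple of $\kappa M$. Hence $M\le C$.

The field $U=(v,\tth/\ve)$ solves
\[
U_t+v\cdot\nabla U-\Delta U+\nabla p=-\dv_x\av{w\otimes w_h}
\]
on $\T^2$. By \eqref{Z1}, $\|\nabla_xw\|^2\le CJ$. Taking the inner product with $-\Delta U$ and using Ladyzhenskaya's inequality, we find
\[
\tfrac d{dt}\|\nabla U\|^2\le C\|\nabla v\|^2\|\nabla U\|^2+C\omega^2J .
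\]
The functions $\|\nabla U\|^2$ and $\omega^2J$ have bounded integrals over unit intervals, and $\|\nabla U(0)\|\le C$. The uniform Gronwall lemma gives $\|\nabla U\|\le C$ on $(0,T)$. Thus $U$ is bounded in $L^8$, and \eqref{heat} gives $\|U(t)\|_\infty\le C(1+t^{-1/4})$.

It follows that the left side of \eqref{boot} is at most $\kappa/4+C\ve^{1/2}\omega\le\kappa\omega/2$. By continuity, the solution is strong and satisfies these bounds for all $t>0$. For $t\ge1$ they give \eqref{absorb}.
\end{proof}

For fixed $\ve$, solutions satisfying \eqref{absorb} are eventually bounded in every $H^m$. Their time translates therefore subconverge to complete solutions. This proves assertion (i) of Theorem \ref{main} for every force satisfying \eqref{small} and all small $\ve$. It also shows that complete solutions satisfy \eqref{absorb} at all times.

\subsection{Reduction to an integral equation}
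Suppose that we are given distinct points $\xi_1,\dots,\xi_N\in\T^2$, a number $\tau>0$, smooth functions $\sigma_i:\R\to[-6,6]$, and a profile
\[
\Theta'\in C_c^\infty(\T^2\setminus\{\xi_1,\dots,\xi_N\}),\qquad\int\Theta'=-4\pi^2 .
\]

\begin{scheme}\label{scheme}\rm
We construct the force in three steps.

{\bf Step 1:} Put $\tilde\Theta=\tau(1+\Theta')$ and $\Theta=\beta\tilde\Theta$, with $\beta>0$ so small that \eqref{small} holds. Then $\Theta$ has mean zero and equals $\beta\tau$ near each $\xi_i$.

{\bf Step 2:} For a small $\eta>0$, choose smooth $\chi_i$ supported in the disc of radius $\eta$ about $\xi_i$, with $\int\chi_i^2=1$.

{\bf Step 3:} For a small $\alpha>0$, choose even smooth $\varsigma_i$ with $|\varsigma_i|\le6\alpha$ and
\[
\varsigma_i(\vartheta)=\alpha\,\sigma_i\Big(\frac{\vartheta-\beta\tau}{\alpha\beta}\Big)\quad\text{for }\vartheta\ge\beta\tau/2 .
\]
Take $F$ from Lemma \ref{lem:quad}.
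\end{scheme}

The parameters are chosen in the order $\beta$, $\eta$, $\alpha$, the accuracy in Lemma \ref{lem:quad}, and $\ve$. We write
\[
v=\alpha V,\qquad\theta=\Theta+\alpha\beta\varphi,\qquad y_i(t)=\varphi(t,\xi_i).
\]
Let $G(t,x)$ be the heat kernel of $\T^2$, and let $\nabla^\perp=(-\partial_2,\partial_1)$. The Stokes flow generated by a point stress is
\[
Y(t,\cdot)=e^{t\Delta}\PP\dv(\sE\delta_0)=\nabla^\perp\partial_1\partial_2\int_t^\infty G(s,\cdot)\,ds .
\]
For $\Psi\in C_c^\infty(\T^2\setminus\{\xi_i\})$ we define the matrix kernel
\begin{equation}\label{H}
H^\Psi_{ji}(t)=\int_0^t\!\!\int_{\T^2}\Psi(x)\,Y(s,x-\xi_i)\cdot\nabla G(t-s,x-\xi_j)\,dx\,ds .
\end{equation}
Away from $x=0$, the functions $Y$ and $\nabla G$ and their derivatives are $O(e^{-t})$. Hence $H^\Psi=O(te^{-t})$.

To measure the errors we use two exponential weights, as in \cite{VvG}. A \emph{history} is a continuous function $a$ of $t\le0$ and possibly of $(x,\zeta)$. Let $|a|_t$ be its supremum over the times $[t-1,t]$. For $\theta$ and $\varphi$, let $|a|_t$ be instead the $C^{1/4}$ norm in $(t,x)$ over these times. Put $\|a\|_{(\gamma)}=\sup_{t\le0}e^{\gamma t}|a|_t$.

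A map $\cF$ on a closed ball of $\|\cdot\|_{(0)}$ is \emph{regular with constant $\ell$} if it commutes with translations to the past, and there are linear maps $\cF'[a]$ with the following two properties. Both $\cF$ and $\cF'[a]$ are $\ell$-Lipschitz in $\|\cdot\|_{(\gamma)}$ for $\gamma=\frac14,\frac12$. Also, for some finite $C$,
\begin{equation}\label{rem}
\|\cF[\bar a]-\cF[a]-\cF'[a](\bar a-a)\|_{(1/2)}\le C\|\bar a-a\|_{(1/4)}^2 .
\end{equation}
The \emph{size} of $\cF$ is the larger of $\ell$ and $\sup\|\cF\|_{(0)}$. Such maps act on functions of $t\in\R$ through their histories.

Convolutions with kernels integrable against $e^{t/2}$ are regular, and so are substitutions into smooth functions. Sums, products and compositions of regular maps are regular by the usual rules of differentiation.

\begin{lemma}\label{lem:fix}
Let $\cF[a,b]$ be regular and map into the ball on which $a$ varies. If its constant is $\frac12$ in $a$ and $\ell$ in $b$, then it has a unique fixed point $a[b]$, which is regular with constant $2\ell$.
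\end{lemma}
\begin{proof}
The ball is complete for $\|\cdot\|_{(1/4)}$, so the contraction principle gives $a[b]$ and the Lipschitz bounds. Put $a'=(1-\cF'_a)^{-1}\cF'_b$. The remainder $e=a[\bar b]-a[b]-a'(\bar b-b)$ satisfies
\[
\|e-\cF'_ae\|_{(1/2)}\le C\|\bar b-b\|^2_{(1/4)}
\]
by \eqref{rem}, and $\cF'_a$ has norm at most $\frac12$.
\end{proof}

\begin{theorem}\label{thm:reduce}
Given $\delta'>0$, the parameters in Scheme \ref{scheme} can be chosen so that the following holds for all small $\ve$. There is a regular map $\cE$ of size at most $\delta'$ on the histories $z$ with values in $[-6,6]^N$, such that $u\mapsto y$ is a bijection from the complete solutions of \eqref{NS} onto the bounded continuous solutions on $\R$ of
\begin{equation}\label{volt}
y=\tau H^{\Theta'}*z+\cE[z],\qquad z_i=\sigma_i(y_i).
\end{equation}
The history of $u$ is a regular function of the history of $z$.
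\end{theorem}
\begin{proof}
Define
\[
\cR\Pi(t)=\int_0^\infty e^{s\Delta}\PP\dv\Pi(t-s)\,ds ,
\]
and let $\cS$ be the same operator without $\PP$, acting on vector fields. By \eqref{heat} and its H\"older version, both are regular. The operator $\cS$ maps bounded histories to $C^{1/4}$ histories. Define also
\[
\cO_\ve\Pi(t,x,\zeta)=\int_0^\infty\!\!\int_{\R^2\times\T}O(s,x',\zeta')\,\Pi(t-\ve^2s,x-\ve x',\zeta-\zeta') .
\]
By \eqref{oseen}, $\cO_\ve$ has an absolute bound on bounded histories. Moreover, $\cO_\ve-\cO_0$ has constant $O(\ve^{1/4})$ on histories that are $C^{1/4}$ in $(t,x)$. Complete solutions are exactly the bounded solutions on $\R$ of
\begin{eqnarray}
&&w=w_F-\cO_\ve(\theta e_3\odot w+\ve v\odot w+\ve w\otimes w),\label{dw}\\
&&V=-\cR\big(\alpha V\otimes V+\alpha^{-1}\av{w_h\otimes w_h}\big),\label{dV}\\
&&\varphi=-\cS\big(\tilde\Theta V+\alpha\varphi V+\ve(\alpha\beta)^{-1}\av{w_3w_h}\big),\label{dphi}
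\end{eqnarray}
where $w_F=(-\Delta_\ve)^{-1}\PP_\ve F$.

{\bf Step 1: elimination of $w$.} Let $(\theta,v)$ range over a bounded set of histories with $|\theta|\le\kappa$. Evaluating the symbol at zero horizontal frequency gives $\cO_0(\theta e_3\odot W)=-\theta\partial_\zeta^{-1}W$. So \eqref{W} reads $W=W_F-\cO_0(\theta e_3\odot W)$, where $W_F=(-\partial_\zeta^2)^{-1}F=w_F+O(\ve)$. For $w^\sharp=w-W(\cdot,\cdot,\theta)$, equation \eqref{dw} becomes
\[
w^\sharp=w_F-W_F-(\cO_\ve-\cO_0)(\theta e_3\odot W)-\cO_\ve(\theta e_3\odot w^\sharp+\ve v\odot w+\ve w\otimes w).
\]
Since $\kappa$ is small, this is a contraction on any fixed ball when $\ve$ is small, and its solution is $O(\ve^{1/4})$. On a ball of that radius, the constant with respect to $(\theta,v)$ is also $O(\ve^{1/4})$. By Lemma \ref{lem:fix}, $w^\sharp$ is a regular function of $(\theta,v)$ of size $O(\ve^{1/4})$.

{\bf Step 2: bounds independent of $\alpha$.} Consider a complete solution. By \eqref{absorb} and \eqref{eqth}, $\theta$ is bounded in $C^{1/4}$ uniformly in $\ve$, so Step 1 applies. By \eqref{quad}, $\av{w_h\otimes w_h}$ is then a scalar function times $I$, which $\PP\dv$ annihilates, plus a tensor bounded by $C_\eta\alpha$. Here $C_\eta$ is independent of $\alpha$, $F$ and $\ve$.

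Taking the inner product of \eqref{eqv} with $v$, we find arbitrarily early times at which $\|v\|_{L^8}\le C\|\nabla v\|\le C_\eta\alpha$. Starting from such a time, \eqref{heat} gives
\[
\sup\|v\|_{L^8}\le C_\eta\alpha+C\sup\|v\|_{L^8}^2
\]
on every finite interval, with $C$ absolute. For small $\alpha$, continuity yields $\|v\|_{L^8}\le C_\eta\alpha$ at all times. Then \eqref{dV} and \eqref{dphi} give
\[
\|V\|_{(0)}+\|\varphi\|_{(0)}\le R,
\]
where $R$ depends on $\eta$ but not on the later parameters. We may enlarge $R$ freely.

{\bf Step 3: elimination of $V$.} If $\alpha R\le\tau/2$, then $\varsigma_i(\theta)=\alpha\sigma_i(\varphi)$ on the support of $\chi_i$. On the balls of radius $R$, equation \eqref{dV} thus reads
\[
V=\cR\Big(\sE\sum_i\chi_i^2\sigma_i(\varphi)\Big)+\cE_0[\varphi,V].
\]
The size of $\cE_0$ is made arbitrarily small by choosing $\alpha$, then the accuracy in Lemma \ref{lem:quad}, then $\ve$. Solving for $V$ by Lemma \ref{lem:fix} and substituting in \eqref{dphi}, we obtain
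\begin{equation}\label{phi}
\varphi=\cT\Big[\sum_i\chi_i^2\sigma_i(\varphi)\Big]+\cE_1[\varphi],\qquad\cT a=-\cS\big(\tilde\Theta\,\cR(\sE a)\big),
\end{equation}
where $\cE_1$ has arbitrarily small size.

{\bf Step 4: point values.} Since $\dv(\tilde\Theta V)=V\cdot\nabla\tilde\Theta$, the operator $\cT$ uses $\cR(\sE a)$ only on the support of $\Theta'$. This set is at a positive distance from the points $\xi_i$. Thus, for $a$ supported close to these points, $\cT$ is bounded from $L^1_x$ valued histories to $C^{1/4}$ histories, uniformly in $\eta$. In particular, solutions of \eqref{phi} lie in a ball independent of $\eta$. On this ball the map
\[
\cE_2[\varphi]=\cT\Big[\sum_i\chi_i^2\big(\sigma_i(\varphi)-\sigma_i(\varphi(\cdot,\xi_i))\big)\Big]
\]
has size $O(\eta^{1/4})$.

For given $z$, solve $\varphi=\cT[\sum_i\chi_i^2z_i]+\cE_1[\varphi]+\cE_2[\varphi]$ by Lemma \ref{lem:fix}. The solution differs from the first term by a regular function of $z$ of small size. It satisfies \eqref{phi} if $z_i=\sigma_i(\varphi(\cdot,\xi_i))$, and every solution of \eqref{phi} arises in this way.

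Finally, the value of the first term at $\xi_j$ is a convolution in time. After an integration by parts, its kernel is $\tau H^{\Theta'}_{ji}$ with $Y(s,\cdot-\xi_i)$ replaced by $Y(s,\cdot)*\chi_i^2$. This kernel tends to $\tau H_{ji}^{\Theta'}$ in $L^1(e^{t/2}dt)$ as $\eta\to0$, which proves \eqref{volt}.
\end{proof}

\section{Design of the kernel}
We choose $\Theta'$ so that the first $n$ signals act as slow integrators, and all other couplings have prescribed time integrals. Write $|||r|||=\int_0^\infty e^{t/2}|r(t)|\,dt$, and likewise for measures.

\subsection{Static couplings}

\begin{lemma}\label{lem:onto}
The map $\Psi\mapsto\big(\int_0^\infty H^\Psi dt,\int\Psi\big)$ sends $C_c^\infty(\T^2\setminus\{\xi_i\})$ onto $\R^{N\times N}\times\R$.
\end{lemma}
\begin{proof}
Let $Y_0=\int_0^\infty Y\,dt$, and let $G_0$ be the Green function of $-\Delta$ on $\T^2$. Both are analytic away from $0$. Near $0$, up to analytic functions,
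\[
Y_0=\nabla^\perp\frac{x_1x_2}{4\pi|x|^2}=-\frac{(x_1^2-x_2^2)\,x}{4\pi|x|^4},\qquad\nabla G_0=-\frac x{2\pi|x|^2}.
\]
If the map is not onto, there is a nontrivial relation
\[
c_0+\sum_{i,j}c_{ji}\,Y_0(x-\xi_i)\cdot\nabla G_0(x-\xi_j)=0 .
\]
Place the origin at $\xi_l$. The singularity of order $|x|^{-2}$ gives $c_{ll}=0$.

Put $a=\sum_{j\ne l}c_{jl}G_0(\cdot-\xi_j)$. Multiplying the relation by $|x|^4$, we see that $|x|^2$ divides the power series $(x_1^2-x_2^2)\,x\cdot\nabla a$. Hence it divides each homogeneous part of $a$ of positive degree. Since $\Delta a$ is constant, the parts of degree at least three are harmonic, and so they vanish. The Hessian of $a$ is therefore constant near $\xi_l$. By analyticity it is constant up to the points $\xi_j$, which forces $c_{jl}=0$. As $l$ is arbitrary, all $c_{ji}$ vanish, and then so does $c_0$.
\end{proof}

\subsection{Integrators}
Let $G^\infty$ and $Y^\infty$ be the counterparts of $G$ and $Y$ on $\R^2$. Direct computation gives
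\begin{equation}\label{plane}
\nabla G^\infty=-\frac{x\,e^{-|x|^2/4t}}{8\pi t^2},\qquad
x\cdot Y^\infty=-(x_1^2-x_2^2)\int_t^\infty\frac{e^{-|x|^2/4s}}{16\pi s^3}\,ds .
\end{equation}
Fix a nonzero $\chi\ge0$ in $C_c^\infty(1,2)$, and set
\[
\Psi_1=(x_1^2-x_2^2)\chi(|x|),\qquad\Psi_\rho(x)=\rho^{-2}\Psi_1(x/\rho).
\]
Then $\Psi_\rho$ is even, has mean zero, and has $L^1$ norm independent of $\rho$. Define
\[
k_\rho(t)=\int_0^t\!\!\int\Psi_\rho\,Y^\infty(s)\cdot\nabla G^\infty(t-s)\,dx\,ds=\rho^{-4}k_1(t/\rho^2).
\]
By \eqref{plane} the integrand is nonnegative, and
\begin{equation}\label{k1}
0\le k_1(t)\le C(1+t)^{-2},\qquad k_1(t)\ge c\,t^{-2}\quad\text{for }t\ge2 .
\end{equation}
From now on, $c$ and $C$ are positive constants independent of $\rho$. Put
\[
\tau=\Big(\int_0^1k_\rho\Big)^{-1}\asymp\rho^2,\qquad
\Lambda=\int_0^1t\,k_\rho\,dt\asymp\log\frac1\rho,\qquad k=\tau k_\rho\mathbf 1_{[0,1]} .
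\]
Thus $k$ is a probability density.

\begin{lemma}\label{lem:kernel}
Let $n\le N$ and $M\in\R^{N\times N}$. There is $C_0\ge1$ such that, for every small $\rho$, some profile $\Theta'$ as in Section 3.2 satisfies
\[
\tau H^{\Theta'}=k\begin{pmatrix}I_n&0\\0&0\end{pmatrix}+\tau r,\qquad|||r|||\le C_0,\qquad\int_0^\infty r\,dt=M .
\]
\end{lemma}
\begin{proof}
Consider first $\Psi=\Psi_\rho(\cdot-\xi_l)$. For $x$ in a fixed small disc about $0$,
\begin{align*}
Y(t,x+\xi_l-\xi_i)&=\delta_{li}\mathbf 1_{t\le1}Y^\infty(t,x)+O_{C^1}(e^{-t}),\\
\nabla G(t,x+\xi_l-\xi_j)&=\delta_{lj}\mathbf 1_{t\le1}\nabla G^\infty(t,x)+O_{C^1}(e^{-t}).
\end{align*}
This follows from the method of images for $t\le1$, and from Fourier series for $t\ge1$. We insert these expansions in \eqref{H}.

The product of the two remainders contributes $O(1)$ in $|||\cdot|||$. The principal parts are odd in $x$, and by scaling the time integrals of their absolute values are $O(1/|x|)$. Since $\Psi_\rho$ is even, in a mixed product we may subtract from the remainder its value at $x=0$. This gains a factor $|x|$, so the mixed products also contribute $O(1)$.

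The product of the principal parts occurs only for $i=j=l$. It equals $k_\rho$ for $t\le1$, lies between $0$ and $k_\rho\le C$ for $1<t\le2$, and vanishes afterwards.

Summing over $l\le n$ gives the stated form of the kernel, with a bounded remainder. We then correct $\int r$ and $\int\Theta'$ using a fixed linear right inverse of the map in Lemma \ref{lem:onto}. The correction is bounded in a fixed finite dimensional space, so $|||r|||$ remains bounded.
\end{proof}

\begin{lemma}\label{lem:integ}
For small $\rho$ there is a measure $B$ on $[0,\infty)$ with $|||B|||\le C/\Lambda$ and the following property. Bounded continuous functions $y,q$ on $\R$ satisfy $y-k*y=\tau q$ if and only if
\begin{equation}\label{integ}
y=X+B*q,\qquad X'=q/\Lambda
\end{equation}
for some $X$. In that case $\sup|X|\le\sup|y|$.
\end{lemma}
\begin{proof}
Hats denote Laplace transforms. Let $K(t)=\int_t^1k_\rho$ on $[0,1]$, extended by zero. It is nonincreasing, $K\le C/t$, and $\int K=\Lambda$. Put
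\[
d(\lambda)=\frac{1-\hat k(\lambda)}\tau=\int_0^1k_\rho(t)(1-e^{-\lambda t})\,dt=\lambda\hat K(\lambda).
\]
We bound $d$ from below on $\operatorname{Re}\lambda\ge-1$.

Let $t_1=1/\max(1,|\lambda|)$. On $[0,t_1]$ we have $\operatorname{Re}e^{-\lambda t}\ge e^{-1}\cos1$. By monotonicity of $K$, we have $|\int_{t_1}^1Ke^{-\lambda t}dt|\le C$. Using \eqref{k1}, we find a small $c_1>0$ such that
\begin{equation}\label{low}
|\hat K(\lambda)|\ge c\log\frac{t_1}{\rho^2}\qquad\text{for }|\lambda|\le c_1\rho^{-2}.
\end{equation}
For larger $|\lambda|$, note that $1-\operatorname{Re}e^{-\lambda t}+2t\ge0$ on $[0,1]$. Keeping only the interval $[2\rho^2,3\rho^2]$, we obtain
\begin{equation}\label{high}
\operatorname{Re}d(\lambda)\ge c\rho^{-2}\Big(1-\Big|\int_2^3e^{-\rho^2\lambda s}ds\Big|\Big)-2\Lambda\ge c\rho^{-2}.
\end{equation}
The last step holds for small $\rho$, because $|\rho^2\lambda|\ge c_1$ and $\operatorname{Re}\rho^2\lambda\ge-\rho^2$.

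So the only zero of $d$ is $\lambda=0$, where $d'(0)=\Lambda$. Hence the function
\[
b(\lambda)=\frac{\hat k(\lambda)}{d(\lambda)}-\frac1{\Lambda\lambda}
\]
belongs to the Hardy space $H^2$ of $\operatorname{Re}\lambda>-1$. We estimate its $L^2$ norm on the boundary line. The second term contributes $O(1/\Lambda)$. By \eqref{low}, the first term contributes $O(1/\Lambda)$ where $|\lambda|\le1/\rho$, and $O(\rho^{1/2})$ where $1/\rho\le|\lambda|\le c_1\rho^{-2}$. By \eqref{high}, the rest contributes $O(\rho^2\|k\|_{L^2})=O(\rho)$.

By the Paley-Wiener theorem, $b=\hat B_1$ with $\|e^tB_1\|_{L^2}\le C/\Lambda$. Set $B=\tau\delta_0+B_1$. Then $|||B|||\le C/\Lambda$ and $\hat B=1/d-1/(\Lambda\lambda)$. Therefore
\[
(\delta_0-k)*B=\tau(\delta_0-K/\Lambda),\qquad\delta_0-k=\tau K',
\]
where $K'$ is the distributional derivative on $\R$. If $y-k*y=\tau q$, these identities show that $X=K*y/\Lambda$ satisfies \eqref{integ} and the stated bound. Conversely, applying $\delta_0-k$ to \eqref{integ} gives $y-k*y=\tau q$.
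\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{main}}
Assertion (i) was obtained in Section 3.1, so we prove (ii). We may assume $\delta<1/2$.

{\bf Step 1: choice of the data.} The field $g(X)+X$ has compact support. Approximate its $8$-periodic extension by a trigonometric polynomial. This gives matrices $\mathsf a\in\R^{n\times m}$, $\mathsf b\in\R^{m\times n}$ and a map $\mathsf s(h)=(\sin(h_j+\varpi_j))_{j\le m}$ such that
\[
\|g(X)+X-\mathsf a\,\mathsf s(\mathsf bX)\|_{C^1([-4,4]^n)}<\delta/2 .
\]
Take $N=n+m$, any distinct points $\xi_i$, and
\[
M=\begin{pmatrix}0&\mathsf a\\ \mathsf b&0\end{pmatrix}.
\]
Let $C_0$ and $\Theta'$ be given by Lemma \ref{lem:kernel}, and put $c_*=1/(4C_0)$. Choose a smooth odd function $\psi$ with $\psi(s)\le-c_*s$ for $s\ge0$, with equality on $[0,2]$, and with $\psi(s)=-(C_0+1)s$ for $s\ge3$.

For small $\rho$ there is a smooth, odd, nondecreasing $\sigma$ such that
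\begin{align*}
\sigma(s)&=s+\tau\psi(s)&&\text{for }|s|\le5,\\
\sigma(s)&\le\min\{6,(1-\tau C_0-\tau)s\}&&\text{for }s\ge3 .
\end{align*}
Let $\sigma_i=\sigma$ for $i\le n$, and let $\sigma_{n+j}(s)=c_*\sin(s/\tau+\varpi_j)$. We apply Theorem \ref{thm:reduce} with $\delta'=\tau/\Lambda$.

From now on $y$ denotes the first $n$ signals, and $\tau h$ the last $m$. Scalar functions act componentwise, so $z=(\sigma(y),c_*\mathsf s(h))$.

{\bf Step 2: a bound for every solution.} Let $M_y=\sup|y|$ for a bounded solution of \eqref{volt}. If $M_y\ge3$, then $|z|\le\sigma(M_y)$, and so
\[
M_y\le(1+\tau C_0)(1-\tau C_0-\tau)M_y+\tau/\Lambda<M_y .
\]
Hence $M_y<3$. By Lemma \ref{lem:integ}, equation \eqref{volt} then gives \eqref{integ} with $|X|\le3$, together with
\begin{equation}\label{qh}
(q,h)=\big(k*\psi(y),\,0\big)+r*z+\tau^{-1}\cE[z].
\end{equation}
Conversely, a bounded solution of \eqref{integ} and \eqref{qh} with $|y|\le5$ solves \eqref{volt}.

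{\bf Step 3: the reduced vector field.} Let $P:\R\to[-4,4]$ be smooth, with bounded derivatives, and equal to the identity on $[-3,3]$. For $X_0\in\R^n$ we solve \eqref{qh} for a history $(q,h)$, where now
\begin{equation}\label{cut}
X(t)=X_0-\frac1\Lambda\int_t^0q\,ds,\qquad y=P(X)+B*q .
\end{equation}
Consider the ball of radius $\sup_{[-5,5]}|\psi|+6C_0+1$. On it, $|y|\le4+C/\Lambda\le5$, and the right side of \eqref{qh} maps it into itself. The solutions of Step 2 lie in this ball.

For $\gamma=\frac14,\frac12$, the map $q\mapsto y$ has constant $O(1/\Lambda)$ in $\|\cdot\|_{(\gamma)}$. The right side of \eqref{qh} therefore has constant
\[
c_*C_0+O(1/\Lambda)\le\tfrac12
\]
in $(q,h)$. The proof of Lemma \ref{lem:fix} gives a unique solution. It is Lipschitz in $X_0$, uniformly in $\rho$, and it has a first order Taylor expansion with a quadratic remainder that is uniform in $X_0$. Thus
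\[
\tilde g(X_0)=q(0)/c_*
\]
is of class $C^1$. Translates of the solution to the past solve the same problem with $X_0$ replaced by $X(t)$. By uniqueness, $X'=\mu\tilde g(X)$ for $t\le0$, where $\mu=c_*/\Lambda$.

{\bf Step 4: consistency.} Put $g_0(X)=\psi(X)/c_*+\mathsf a\,\mathsf s(\mathsf bX)$, and let $|X_0|\le3$. By \eqref{cut},
\[
\|X-X_0\|_{(1/4)}+\|y-X_0\|_{(1/4)}=O(1/\Lambda).
\]
Since $\int k=1$ and $\int r=M$, the constant history $(c_*g_0(X_0),\mathsf bX_0)$ solves \eqref{qh} up to $O(1/\Lambda)$. By contraction, $(q,h)$ is within $O(1/\Lambda)$ of it in $\|\cdot\|_{(1/4)}$.

Now differentiate \eqref{qh}-\eqref{cut} in $X_0$. The coefficients $P'(X)$, $\psi'(y)$, $\sigma'(y)$ and $\mathsf s'(h)$ are within $O(1/\Lambda)$ of $1$, $\psi'(X_0)$, $1$ and $\mathsf s'(\mathsf bX_0)$ in $\|\cdot\|_{(1/4)}$. The derivative of $\tau^{-1}\cE$ is $O(1/\Lambda)$. Hence the constant history $(c_*g_0'(X_0),\mathsf b)$ solves the differentiated system up to $O(1/\Lambda)$ in $\|\cdot\|_{(1/2)}$. Using the contraction again, we conclude that
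\[
\|\tilde g-g_0\|_{C^1([-3,3]^n)}=O(1/\Lambda).
\]
We fix $\rho$ so small that this is less than $\delta/2$. Since $\psi(X)=-c_*X$ on $Q$, we have $\|\tilde g-g\|_{C^1(Q)}<\delta$.

If $1\le|X|\le3$ and $|X_i|=|X|$, then
\[
\tilde g_i(X)\operatorname{sign}X_i\le-1+\delta<-\tfrac12 .
\]
So an orbit that stays in $[-3,3]^n$ for all $t\in\R$ stays in $(-1,1)^n$.

{\bf Step 5: conjugacy.} By Step 2, the history of a complete solution at any time solves the problem of Step 3. Its function $X$ is therefore an orbit of $\mu\tilde g$ in $A(\tilde g)$.

Conversely, take such an orbit. By uniqueness, the histories attached to its points fit together into functions on $\R$. These solve \eqref{integ} and \eqref{qh}, because $P(X)=X$. Theorem \ref{thm:reduce} then gives a complete solution $u$, and we set $\Phi(X(0))=u(0)$.

The history of $u$ depends on $X_0$ in a Lipschitz way in $L^\infty$ over $[-1,0]$. By parabolic smoothing, $\Phi$ is Lipschitz into $H^2$. On the other hand,
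\[
y(0)=X_0+(B*q)(0),
\]
and the last term has Lipschitz constant $O(1/\Lambda)$ in $X_0$. We may assume that this constant is less than $\frac12$. Since $y(0)$ is a continuous affine function of $u(0)\in H^2$, the map $\Phi$ is injective and has a Lipschitz inverse. This proves the theorem.

\subsection{Proof of Corollary \ref{cor}}
After scaling, $\Sigma$ is the maximal invariant set of a compact trapping region $\mathcal U$, with smooth boundary, inside the open Euclidean unit ball. Each component of the region between $\partial\mathcal U$ and the unit sphere meets $\partial\mathcal U$. By \cite[Theorem 8.1]{Mi}, this region carries a Morse function that is minimal on $\partial\mathcal U$, maximal on the sphere, and has no critical point of index zero. Extend the given field by the negative gradient of this function, and by $-X$ outside the ball, interpolating in collars. Call the result $g$.

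The field $g$ satisfies Axiom A and has no cycles. By the $\Omega$-stability theorem \cite{PS}, every nearby $\tilde g$ has an attractor $\tilde\Sigma$ that is orbit equivalent to $\Sigma$. Its other basic sets are finitely many hyperbolic equilibria with nontrivial unstable manifolds, and there are no cycles. Apply Theorem \ref{main} and put $\Sigma'=\Phi(\tilde\Sigma)$.

Choose a small closed neighborhood of $\Sigma'$ in $H^2$. Any orbit in $\cA$ that stays in it for all $t\le0$ lies in $\Sigma'$. If solutions starting arbitrarily close to $\Sigma'$ could leave this neighborhood, their exit times would tend to infinity. A limit of their translates would be an orbit in $\cA$ that stays in the neighborhood for $t\le0$ and reaches its boundary at $t=0$, which is impossible. So $\Sigma'$ is stable. The limit sets of nearby solutions lie in $\Sigma'$ for the same reason.

Finally, let $\mathcal K$ be a nonempty compact stable invariant set. It lies in $\cA$, and it contains the unstable manifold of each equilibrium that belongs to it. As there are no cycles, $\mathcal K$ meets $\Sigma'$. Stability of $\mathcal K$ and transitivity of $\Sigma'$ then give $\Sigma'\subset\mathcal K$.

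\section{Concluding remarks}
We have combined a quadratization of the stress, a relative energy estimate for weak solutions, and a designed feedback kernel. Together they show that every dissipative finite dimensional system is, up to a small $C^1$ error, the entire long time dynamics of a steadily forced viscous fluid. In particular, the smallest dimension of a minimal attractor of the Navier-Stokes equations can be arbitrarily large.

The force and the thickness of the box depend on the target dynamics. We have therefore not proved Kolmogorov's conjectures in their original form, where the domain and the force are fixed and the viscosity tends to zero. The proof also uses a thin third direction in an essential way, and it does not cover the global attractor on a cube or in two dimensions.

\end{document}
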